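# Contractible 3-manifolds without tight contact structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct contractible open 3-manifolds, and an open 3-manifold with a taut foliation by planes, that carry no tight contact structure of either sign.

**Résumé.** On construit des variétés ouvertes contractiles de dimension 3, ainsi qu'une variété ouverte munie d'un feuilletage tendu par plans, qui ne portent aucune structure de contact tendue, ni positive ni négative.

## 1. Introduction

A 3-manifold is *open* if it is connected, non-compact and without boundary. It is *irreducible* if each embedded sphere bounds a ball. Ever since tight contact structures were introduced [El1], a basic problem has been to decide which manifolds carry one, and in particular whether every irreducible orientable 3-manifold does so for at least one orientation. We show that for open manifolds the answer is no, even in the contractible case.

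**Theorem 1.1.** *There is a continuum of pairwise non-diffeomorphic, irreducible, contractible open 3-manifolds that carry no tight contact structure, positive or negative.*

On closed irreducible manifolds, a cooriented taut foliation yields tight structures of both signs [ET]. This also fails on open manifolds.

**Theorem 1.2.** *There is an orientable, irreducible open 3-manifold, covered by $\mathbb R^3$, that carries no tight contact structure of either sign, although it has a foliation by planes, defined by a closed 1-form, with a closed transversal meeting every leaf.*

The first manifold with no positive tight structure was found by Etnyre and Honda [EH1], and Lisca and Stipsicz [LS] determined all the closed Seifert manifolds with this property. These manifolds all carry negative tight structures. To our knowledge, the only manifolds known to carry none of either sign were reducible ones, obtained from them by connected sum.

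In the other direction, a closed orientable irreducible manifold carries tight structures if its first Betti number is positive [Ga, ET] or if it is toroidal [Co2, HKM]. Among open manifolds, $\mathbb R^3$ has a unique positive tight structure [El2], and many interiors of compact manifolds have uncountably many [Tr, MS].

Our obstruction is not located in any compact part of the manifold: every compact subset of our examples embeds in $\mathbb R^3$. The question for closed irreducible manifolds is not settled here.

The method has a parallel in Colin's work on toroidal manifolds [Co2]. Along an incompressible torus, he inserts a layer in which the contact plane makes $n$ turns. He then controls the number of turns by embedding compact pieces in a rotating model, and by reading that number on the Thurston–Bennequin invariant of curves crossing the layer.

We also count turns. Our manifolds are increasing unions of solid tori, chosen so that in a tight structure each one forces more turns on those inside it. A fixed Legendrian knot would then have Thurston–Bennequin invariant $-\infty$. Colin's construction also shows that every other irreducible manifold exhausted by pieces with toral boundary carries a tight structure (Section 3). For our contractible family, the count of turns is the only obstruction (Theorem 4.2).

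We now fix the vocabulary. Manifolds are smooth and oriented. A contact structure $\xi=\ker\alpha$ is *positive* if $\alpha\wedge d\alpha>0$, which we assume unless otherwise stated. Our examples have $H^1(\,\cdot\,;\mathbb Z/2)=0$, so all plane fields on them are coorientable.

A knot tangent to $\xi$ is *Legendrian*. Its *twisting* relative to a given framing is the number of right-handed turns that $\xi$ makes with respect to that framing. For the Seifert framing of a null-homologous knot, this is the Thurston–Bennequin invariant $tb$. Any knot can be made Legendrian by a small isotopy, and a *stabilization* lowers the twisting by one. The structure is *tight* if no Legendrian knot with $tb=0$ bounds an embedded disc, and *universally tight* if its lift to the universal cover is tight.

We use Giroux's convex surfaces and their dividing sets $\Gamma$ through the following facts [Gi, Ka, Ho].

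- A torus containing a Legendrian curve of negative twisting, relative to the torus, can be made convex by a small isotopy fixing the curve.
- A Legendrian curve $c$ on a convex surface has twisting $-\frac12\#(c\cap\Gamma)$.
- In a tight manifold, the dividing set of a convex torus consists of a positive even number of parallel essential curves. Any essential simple closed curve transverse to $\Gamma$ can be made Legendrian by a small isotopy through convex tori.

In particular, the dividing curves on the convex boundary of a solid torus in a tight manifold are never meridians.

## 2. A stock of results on twisting

This section gathers the known results we need and draws one consequence from them, Lemma 2.4.

Let $U=\mathbb R/\mathbb Z\times D^2$, with coordinates $(\theta,z=x+iy)$ and orientation $d\theta\wedge dx\wedge dy$. Put $\mu=\{0\}\times\partial D^2$ and $\lambda=\mathbb R/\mathbb Z\times\{1\}$. The *slope* of $a\mu+b\lambda$ is $a/b$.

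A *core* of a solid torus is a knot isotopic in it to the central circle. The longitude $\lambda$ frames every core. Two solid tori $N\subset\operatorname{Int}N'$ are *concentric* if $N'\setminus\operatorname{Int}N\simeq T^2\times[0,1]$.

### 2.1. Standard tubes

**The model**

A *standard tube of twisting $t$* is a tight solid torus whose boundary is convex with two dividing curves of integer slope $t$. For $t<0$, an example is
$$\big(U,\ \ker(\cos(2\pi t\theta)\,dx+\sin(2\pi t\theta)\,dy)\big).$$
This is the equation of a torsion layer with $|t|$ turns, the tori being replaced by discs.

**Lemma 2.1** [Gi, Ka, Ho]. *A Legendrian knot has arbitrarily small tubular neighbourhoods that are standard tubes whose dividing curves give its contact framing. If $N,N'$ are standard tubes, any orientation-preserving diffeomorphism $N\to N'$ that matches the dividing slopes is isotopic, through embeddings, to a contact embedding into $\operatorname{Int}N'$.*

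The second assertion combines Giroux's flexibility theorem with the uniqueness of the tight structure for these boundary conditions. It follows that a standard tube of twisting $t$ has a Legendrian core of twisting $t$. Stabilizing this core shows that it contains concentric standard tubes of every smaller twisting.

**Comparison across an annulus**

**Lemma 2.2** [Ho]. *Let $L,L'$ be disjoint Legendrian knots in a tight manifold $M$. Suppose that an annulus properly embedded in their exterior joins a curve $c$ on the torus around $L$ to a curve $c'$ on the torus around $L'$. Let $i,i'$ be the geometric intersection numbers of $c,c'$ with the contact longitudes, and assume $i>i'>0$. In some framing of $L$, let $t$ be its twisting and $r\ne\infty$ the slope of $c$. Then:*

*(a) $r\ge t-1$;*

*(b) if $r>t+1$, then $L$ is smoothly isotopic in $M\setminus L'$ to a Legendrian knot of twisting $t+1$.*

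*Proof.* Take disjoint standard tubes around the knots. Realize $c$ and $c'$ as Legendrian ruling curves, of twistings $-i$ and $-i'$, and make the annulus convex. The imbalance principle [Ho, Proposition 3.17] gives a bypass along $c$.

By [Ho, Lemma 3.15], attaching it thickens the tube around $L$ to a solid torus with two dividing curves. Their slope is the last Farey neighbour of $t$ met when travelling from $t$ to $r$ in the increasing direction, through $\infty$ if necessary.

If $r<t-1$, this slope is $\infty$, which contradicts tightness. If $r>t+1$, it is $t+1$, and we take a Legendrian core of the new tube. ∎

### 2.2. Knots in the sphere

For a knot type $K$ in $S^3$, let $\overline{tb}(K)$ be the largest $tb$ of its Legendrian representatives in the standard structure, and let $\bar K$ be its mirror image. Let $Q$ be the *square knot*, the sum of the left-handed and right-handed trefoils. It is its own mirror image.

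A *pattern* is an oriented knot $P\subset\operatorname{Int}U$ that is null-homologous in $U$ and meets every meridian disc. It therefore meets every transverse meridian disc at least twice. Write $P[m]$ for its image under $(\theta,z)\mapsto(\theta,e^{2\pi im\theta}z)$, and $\bar P$ for its image under $(\theta,z)\mapsto(\theta,\bar z)$.

We regard $U$ as an unknotted solid torus in $S^3$ with Seifert longitude $\lambda$. The mirror image of the knot $P[m]$ is then $\bar P[-m]$. If $P$ is the Whitehead curve, the $P[m]$ are twist knots.

**Theorem 2.3.**

1. [Be] *$\overline{tb}(K)\le 2g(K)-1$, where $g$ is the genus.*
2. [EH2, EH3] *The trefoils have $\overline{tb}=1$ and $-6$, and $\overline{tb}(K\#K')=\overline{tb}(K)+\overline{tb}(K')+1$. Hence $\overline{tb}(K\#Q)=\overline{tb}(K)-3$.*
3. [DP] *$\overline{tb}(K)+\overline{tb}(\bar K)=-a(K)$, where $a(K)$ is the least size of a grid diagram of $K$.*
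4. [KMS] *For a pattern $P$, each knot type occurs only finitely often among the $P[m]$.*
5. [ENV] *If $P$ is the Whitehead curve, with either clasp, then $\overline{tb}(P[m])\le1$ for all $m$, and $\overline{tb}(P[m])\le-2m-1$ for $m\ge0$.*
6. [EH4] *Every solid torus in the standard $S^3$ whose core is a left-handed trefoil can be thickened to a concentric standard tube.*

The last statement is part of the uniform thickness of negative torus knots.

### 2.3. Reading the twisting of a tube on a knot

Let $P$ be a pattern, and make $U$ a standard tube of twisting $t$. Denote by $f_P(t)$ the supremum of $tb$ over the Legendrian knots isotopic to $P$ in $\operatorname{Int}U$ (compare the Legendrian satellites of [EV]). By Lemma 2.1, $f_P$ is well defined and non-decreasing, and
$$f_{P[m]}(t)=f_P(t-m).$$
We also set
$$F_P(t)=\sup\{\overline{tb}(P[m]) : m\ge -t-1\}.$$
We write $P\#kQ$ for $P$ with $k$ square knots tied in small balls.

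**Lemma 2.4.** *The function $F_P:\mathbb Z\to\mathbb Z$ is non-decreasing, bounded above, and tends to $-\infty$ as $t\to-\infty$. For every $k\ge0$,*
$$f_{P\#kQ}(t)\le F_P(t)-3k .$$
*For the Whitehead curve, with either clasp, $F_P(t)\le\min(1,2t+1)$.*

*Proof.* Embed a tube of twisting $t$ in $S^3$ as a neighbourhood of the Legendrian unknot with $tb=-1$. The class $\lambda+t\mu$ goes to $\lambda-\mu$, so $P$ goes to $P[-t-1]$. Since $P$ bounds a surface inside $U$, the embedding preserves $tb$. Thus
$$f_P(t)\le\overline{tb}(P[-t-1]).\tag{1}$$
The same argument applied to $P\#kQ$, together with Theorem 2.3(2), gives the stated inequality.

Monotonicity of $F_P$ is clear. A Seifert surface for $P$ in $U$ gives one of the same genus for each $P[m]$, so $F_P$ is bounded above by Theorem 2.3(1).

For $m\ge1$, inequality (1) applied to $\bar P$ gives
$$\overline{tb}(\bar P[-m])\ge f_{\bar P}(m-1)\ge f_{\bar P}(0).$$
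By Theorem 2.3(3),
$$\overline{tb}(P[m])\le-a(P[m])-f_{\bar P}(0).$$
There are finitely many grid diagrams of each size, so $a(P[m])\to\infty$ by Theorem 2.3(4). Hence $F_P(t)\to-\infty$ as $t\to-\infty$.

The last assertion is Theorem 2.3(5). ∎

## 3. Topological reduction of the problem

A *tower* is a union $V=\bigcup_{n\ge0}V_n$ of solid tori with $V_n\subset\operatorname{Int}V_{n+1}$. We first explain why our examples are towers.

**Lemma 3.1.** *Let $V$ be an irreducible open manifold exhausted by compact connected submanifolds $M_n$ bounded by tori. Then one of the following holds:*

*a) the $M_n$ can be chosen with boundary incompressible in $V$;*

*b) $V$ is a tower.*

*Proof.* Add to $M_n$ the relatively compact components of its complement, and pass to a nested subsequence.

Suppose that a component $T$ of $\partial M_n$ is compressible in $V$. By irreducibility, $T$ bounds a solid torus or lies in a ball. In either case it bounds a compact region contained in a solid torus. The side of $T$ opposite to $M_n$ is not compact, so this region contains $M_n$.

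If this happens for infinitely many $n$, every compact set lies in a solid torus and $V$ is a tower. Otherwise we discard finitely many $M_n$. ∎

In case a), Colin's construction applies unchanged.

**Proposition 3.2.** *In case a), $V$ carries a universally tight contact structure.*

*Proof.* We use two results.

- A compact irreducible manifold bounded by a non-empty union of incompressible tori carries a universally tight structure with linear characteristic foliation on the boundary ([Co2, Lemme 4.4], [HKM]).
- If an incompressible torus has linear characteristic foliation and its complement is universally tight, so is the whole manifold ([Co1], [Co2, Théorème 4.3]).

Cut $V$ along all the $\partial M_n$ and apply the first result to each piece. Join the pieces by layers $T^2\times[-1,1]$ with equation $\cos h(s)\,dx+\sin h(s)\,dy=0$, where $h$ is strictly monotone and matches the foliations at both ends. By the second result, every finite union of pieces and layers is universally tight. A disc in the universal cover of $V$ lies over such a union. ∎

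We turn to case b). For solid tori $N\subset\operatorname{Int}N'$, the *wrapping number* $w(N,N')$ is the least number of points in which a core of $N$ meets a meridian disc of $N'$. It is multiplicative for nested solid tori [Sc]. In particular, tying local knots does not change it, so $P\#kQ$ is a pattern whenever $P$ is. The invariant in the next lemma is due to McMillan [Mc].

**Lemma 3.3.** *A tower $V$ is irreducible. If each $V_n$ is null-homologous in $V_{n+1}$, then $V$ is contractible. Among exhaustions by solid tori with non-zero wrapping numbers, the set of primes whose exponent in $w(V_0,V_n)$ is unbounded depends only on $V$.*

*Proof.* Every sphere lies in some $V_n$, where it bounds a ball. If the inclusions are null-homologous, they are null-homotopic, so all homotopy groups of $V$ vanish.

Let $(V'_j)$ be a second exhaustion, and fix $j$ with $V_0\subset\operatorname{Int}V'_j$. For each $k>j$, the number $w(V'_j,V'_k)$ divides the non-zero integer $w(V_0,V_n)$ when $n$ is large. This gives one inclusion between the two sets of primes. The other follows by symmetry. ∎

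## 4. Construction of the two families of examples

A sequence of orientation-preserving embeddings $U\to\operatorname{Int}U$ defines a tower, namely its direct limit. We write $V_n$ for the $n$-th copy of $U$.

**Knotted towers.** For a pattern $P$, let $e_P$ embed $U$ as a tubular neighbourhood of $P$, sending $\lambda$ to the Seifert longitude. Let $V(P_0,P_1,\dots)$ be the tower defined by the maps $e_{P_n}:V_n\to V_{n+1}$. It is contractible, and reversing its orientation replaces each $P_n$ by $\bar P_n$. The idea of tying local knots in Whitehead's construction goes back to Bing and to Kister and McMillan [KM].

**Cabled towers.** For an odd integer $q$, put
$$e_q(\theta,z)=\Big(2\theta,\ e^{2\pi iq\theta}\big(\tfrac12+\tfrac z4\big)\Big).$$
This embeds $U$ as a neighbourhood of a curve of slope $q/2$ on a concentric torus, and sends $\lambda$ to the framing given by that torus. Let $S(q_0,q_1,\dots)$ be the tower defined by the maps $e_{q_n}:V_n\to V_{n+1}$. Reversing its orientation replaces each $q_n$ by $-q_n$.

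The forms $2^{-n}d\theta$ on the $V_n$ fit together into a non-singular closed 1-form. Each leaf of its kernel is an increasing union of meridian discs, hence a plane. The central circle of $V_0$ is transverse to the leaves and meets them all.

The fundamental group is $\mathbb Z[1/2]$. A connected compact subset of the universal cover lies in a copy of $\mathbb R\times D^2$, and so in a ball. That cover is therefore $\mathbb R^3$ [Br].

**Theorem 4.1.**

*a) For any patterns $P_0,P_1,\dots$, there are integers $k_n\ge1$ such that $V(P_0\#l_0Q,\,P_1\#l_1Q,\dots)$ carries no tight contact structure of either sign whenever $l_n\ge k_n$ for all $n$. If every $P_n$ is the Whitehead curve, one can take $k_n=1$.*

*b) The manifold $S(7,-7,7,-7,\dots)$ carries no tight contact structure of either sign.*

Part b) gives Theorem 1.2.

To obtain Theorem 1.1, take a non-empty set $\Sigma$ of odd primes and a sequence $(p_n)$ in $\Sigma$ that takes each value infinitely often. Let $P_n$ be a Whitehead curve inside a tubular neighbourhood of a connected closed $p_n$-braid. Its wrapping number is $2p_n$. Part a) gives a contractible manifold with no tight structure, whose invariant in Lemma 3.3 is $\Sigma\cup\{2\}$. Different sets $\Sigma$ give different manifolds.

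Theorem 4.1 rests on the following count of turns.

**Theorem 4.2.**

*a) Suppose that each pattern $P_n$ contains a left-handed trefoil tied in a ball. Then $V(P_0,P_1,\dots)$ carries a positive tight structure if and only if there are integers $t_n$ such that*
$$t_n\le f_{P_n}(t_{n+1})\qquad\text{for all }n\ge0 .$$

*b) If $S(q_0,q_1,\dots)$ carries a positive tight structure, there are integers $t_n$ such that*
$$t_n\le1\quad\text{and}\quad 2t_{n+1}\ge q_n+\min(t_n,-1)\qquad\text{for all }n\ge0 .$$

Let us deduce Theorem 4.1 from this statement.

For a), put $G_n=\max(F_{P_n},F_{\bar P_n})$ and $b_n=\max G_n$. By Lemma 2.4, each $G_n$ is non-decreasing and tends to $-\infty$ at $-\infty$. Take $k_0=1$, and for $n\ge1$ choose $k_n\ge1$ so large that
$$G_0\circ\dots\circ G_{n-1}(b_n-3k_n)\le-n .$$
The square knot contains a left-handed trefoil for either orientation. So, by Theorem 4.2 and Lemma 2.4, a tight structure of either sign gives integers $t_n$ with
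$$t_n\le G_n(t_{n+1})-3l_n .$$
Then $t_n\le b_n-3k_n$, and hence $t_0\le-n$ for every $n\ge1$. This is impossible.

For Whitehead curves and any $l_n\ge1$, the same inequalities give $t_n\le\min(-2,\,2t_{n+1}-2)$. Hence
$$t_0-2\le2^n(t_n-2)\le-2^{n+2}$$
for every $n$, which is again impossible.

For b), choose either orientation and consider the indices $n$ with $q_n=-7$, so that $q_{n+1}=7$. They form one parity class. For such an $n$, put $s=\min(t_n,-1)$. Then $\min(t_{n+1},-1)\ge(s-7)/2$, and therefore
$$t_{n+2}\ge\frac{s+7}4 .$$
If $t_n\ge-1$, this gives $t_{n+2}\ge3/2$, which is excluded. So $t_n\le-2$ throughout the parity class, and $t_{n+2}\ge(t_n+7)/4>t_n$. We obtain a strictly increasing sequence of integers that is bounded above, a contradiction. ∎

**Remark 4.3.** Some contractible manifolds carry tight structures of only one sign. Let $P$ be the Whitehead curve with one square knot tied in it, and let $c=f_P(0)\le-2$. Since $f_{P[c]}(c)=c$, the constant sequence $t_n=c$ gives a positive tight structure on $V(P[c],P[c],\dots)$. The mirror pattern satisfies
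$$f_{\bar P[-c]}(t)=f_{\bar P}(t+c)\le\min(-2,\,2t-2),$$
so there is no negative one.

**Remark 4.4.** In each of our examples, the complement of a core of $V_0$ is irreducible, and the tori $\partial V_n$ are incompressible in it. By Proposition 3.2, this complement carries universally tight structures of both signs.

## 5. Proof of Theorem 4.2

A tight structure on a solid torus may become overtwisted in a finite cover, and it then embeds in no standard tube. So the estimates of Section 2.3 do not apply directly to the $V_n$. We deal with this differently in the two families.

### 5.1. Knotted towers

Here the local trefoil forces each solid torus into the model.

**Lemma 5.1.** *Let $N$ be a solid torus in a tight manifold $M$ without boundary. Suppose that the core of $N$ contains a left-handed trefoil tied in a ball of $M$. Then $N$ lies in the interior of a concentric standard tube in $M$.*

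*Proof.* By hypothesis, some ball $B\subset M$ meets $N$ in a cylinder $D^2\times[0,1]$ around a knotted arc, and the closure $X$ of $B\setminus N$ is the exterior of a left-handed trefoil. The core of the annulus $X\cap N$ is a meridian both of $N$ and of the trefoil. Let $X'\subset\operatorname{Int}X$ be a smooth copy of $X$, obtained by removing a collar.

An open neighbourhood of $B$ is a tight $\mathbb R^3$, so it is standard [El2]. We may therefore also regard $B$ as a subset of the standard $S^3$, with the same orientation. There, $S^3\setminus\operatorname{Int}X'$ is a solid torus whose core is a left-handed trefoil. By Theorem 2.3(6), it thickens to a standard tube. The boundary $T$ of this tube lies in $X'$, hence in $M\setminus N$. It is parallel to $\partial X'$, and it is convex with two longitudinal dividing curves.

After a small isotopy, $T$ contains a Legendrian meridian $c$ that meets the dividing set twice. Its twisting relative to $T$ is $-1$. The product region between $T$ and $\partial X$ contains an annulus $A$, transverse to $T$, joining $c$ to a meridian of $N$.

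Enlarge $N$ slightly and push its boundary along $A$ until it reaches $c$. We obtain a solid torus $N'\subset M$, concentric with $N$, that has $c$ as a meridian on its boundary. Both $\partial N'$ and $T$ are transverse to $A$ along $c$, so they give $c$ the same framing. We can therefore make $\partial N'$ convex by a small isotopy fixing $c$. Its dividing set then meets $c$ in exactly two points.

The dividing curves of $\partial N'$ are essential, there are at least two of them, and they are not meridians. Each of them thus meets $c$. It follows that there are exactly two and that each meets $c$ once. So $N'$ is a standard tube. ∎

Suppose that $V(P_0,P_1,\dots)$ carries a positive tight structure. Lemma 5.1, applied in $M=\operatorname{Int}V_{n+1}$, gives standard tubes $N_n$, concentric with $V_n$, such that
$$V_n\subset N_n\subset\operatorname{Int}V_{n+1}.$$
Let $t_n$ be the twisting of $N_n$ relative to the longitude of $V_n$. This longitude is the Seifert longitude in $V_{n+1}$, so $N_n$ has a Legendrian core with $tb=t_n$. That core represents the pattern $P_n$ in the tube $N_{n+1}$. Hence $t_n\le f_{P_n}(t_{n+1})$.

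Conversely, suppose that integers $t_n$ satisfy these inequalities. Let $N_n$ be $U$ with the structure of a standard tube of twisting $t_n$. After stabilization, $P_n$ has a Legendrian representative in $\operatorname{Int}N_{n+1}$ with $tb=t_n$. By Lemma 2.1, $e_{P_n}$ is isotopic to a contact embedding $e'_n:N_n\to\operatorname{Int}N_{n+1}$. The direct limit of the $e'_n$ is tight, since every disc in it lies in some $N_n$.

It remains to identify this limit. Starting from $h_0=\mathrm{id}$, isotopy extension gives diffeomorphisms $h_n$ of $U$, isotopic to the identity, such that
$$h_{n+1}\circ e_{P_n}=e'_n\circ h_n .$$
They define an orientation-preserving diffeomorphism from $V(P_0,P_1,\dots)$ to the limit. This proves part a). ∎

### 5.2. Cabled towers

Local knots would destroy the foliation, so here we compare successive cores directly. The use of a vertical annulus follows [EH1]. For cables of positive twisting in general, see [CEM].

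**Lemma 5.2.** *Give $\operatorname{Int}U$ any positive tight structure. Let $K$ be a Legendrian core of $e_q(U)$, of twisting $u$ relative to $e_q(\lambda)$. Then $u\le1$, and $U$ has a Legendrian core whose twisting $t$ satisfies $2t\ge q+\min(u,-1)$.*

*Proof.* Assume first that $u\ne0$. Let $L$ be a Legendrian approximation of the central circle of $U$, stabilized so that its twisting $t$ satisfies $q-2t>0$.

The surface $\{(2\theta,\rho\,e^{2\pi iq\theta}) : 0<\rho\le\frac14\}$, continued inside $e_q(U)$, gives up to isotopy an annulus in the exterior of $K\cup L$. Its boundary has slope $0$ around $K$ and slope $q/2$ around $L$. The intersection numbers of these curves with the contact longitudes are $|u|$ and $q-2t$ respectively.

Suppose that $q-2t>|u|$. Since $q-2t$ is odd, it is at least $3$, and so $q/2>t+1$. By Lemma 2.2(b), an isotopy of $L$ in the complement of $K$ raises $t$ by one. The annulus is carried along by the isotopy, and $q-2t$ remains positive. Repeating this, we reach
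$$0<q-2t\le|u| .\tag{2}$$

Now let $u$ be arbitrary. Stabilize $K$ until its twisting is $\min(u,-1)$. Then (2) gives the second assertion.

Finally, suppose that $u\ge2$, and stabilize $K$ until its twisting is $2$. Since $q-2t$ is odd, (2) gives $q-2t=1$. The intersection numbers are now $2$ on the side of $K$ and $1$ on the side of $L$. Apply Lemma 2.2(a) to $K$, which has twisting $2$ and boundary slope $0$. It gives $0\ge1$, a contradiction. ∎

Suppose that $S(q_0,q_1,\dots)$ carries a positive tight structure. Let $t_n$ be the supremum of the twistings of the Legendrian cores of $V_n$. Lemma 5.2, applied in $V_{n+1}$, shows that $t_n\le1$, so the supremum is attained. It then shows that $2t_{n+1}\ge q_n+\min(t_n,-1)$. This proves part b), and completes the proofs of Theorems 1.1 and 1.2. ∎

## References

[Be] D. Bennequin, *Entrelacements et équations de Pfaff*, Astérisque 107–108 (1983).

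[Br] M. Brown, *The monotone union of open $n$-cells is an open $n$-cell*, Proc. Amer. Math. Soc. 12 (1961).

[CEM] A. Chakraborty, J. Etnyre, H. Min, *Cabling Legendrian and transverse knots*, J. Differential Geom. 126 (2024).

[Co1] V. Colin, *Recollement de variétés de contact tendues*, Bull. Soc. Math. France 127 (1999).

[Co2] V. Colin, *Une infinité de structures de contact tendues sur les variétés toroïdales*, Comment. Math. Helv. 76 (2001). Numbering as in arXiv:math/0012085.

[DP] I. Dynnikov, M. Prasolov, *Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions*, Trans. Moscow Math. Soc. 74 (2013).

[El1] Y. Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier 42 (1992).

[El2] Y. Eliashberg, *Classification of contact structures on $\mathbb R^3$*, Int. Math. Res. Not. (1993).

[ET] Y. Eliashberg, W. Thurston, *Confoliations*, Univ. Lecture Series 13, Amer. Math. Soc. (1998).

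[EH1] J. Etnyre, K. Honda, *On the nonexistence of tight contact structures*, Ann. of Math. 153 (2001).

[EH2] J. Etnyre, K. Honda, *Knots and contact geometry I*, J. Symplectic Geom. 1 (2001).

[EH3] J. Etnyre, K. Honda, *On connected sums and Legendrian knots*, Adv. Math. 179 (2003).

[EH4] J. Etnyre, K. Honda, *Cabling and transverse simplicity*, Ann. of Math. 162 (2005).

[ENV] J. Etnyre, L. Ng, V. Vértesi, *Legendrian and transverse twist knots*, J. Eur. Math. Soc. 15 (2013).

[EV] J. Etnyre, V. Vértesi, *Legendrian satellites*, Int. Math. Res. Not. (2018).

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[Gi] E. Giroux, *Convexité en topologie de contact*, Comment. Math. Helv. 66 (1991).

[Ho] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

[HKM] K. Honda, W. Kazez, G. Matić, *Convex decomposition theory*, Int. Math. Res. Not. (2002).

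[Ka] Y. Kanda, *The classification of tight contact structures on the 3-torus*, Comm. Anal. Geom. 5 (1997).

[KM] J. Kister, D. McMillan, *Locally Euclidean factors of $E^4$ which cannot be imbedded in $E^3$*, Ann. of Math. 76 (1962).

[KMS] M. Kouno, K. Motegi, T. Shibuya, *Twisting and knot types*, J. Math. Soc. Japan 44 (1992).

[LS] P. Lisca, A. Stipsicz, *On the existence of tight contact structures on Seifert fibered 3-manifolds*, Duke Math. J. 148 (2009).

[Mc] D. McMillan, *Some contractible open 3-manifolds*, Trans. Amer. Math. Soc. 102 (1962).

[MS] M. Mj, B. Sen, *Tight contact structures on hyperbolic homology 3-spheres*, arXiv:2404.14698.

[Sc] H. Schubert, *Knoten und Vollringe*, Acta Math. 90 (1953).

[Tr] J. Tripp, *Contact structures on open 3-manifolds*, J. Symplectic Geom. 4 (2006).
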